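# Jacobi's Last Geometric Statement for all caustics, and a four-cusp characterization of ellipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k\ge1$ the $k$-th conjugate locus of a non-umbilic point of an ellipsoid has exactly four cusps, and we locate them. This proves a conjecture of Sinclair; the case $k=1$ is Jacobi's Last Geometric Statement. We also prove both conjectures of Bor and Tabachnikov on the billiard version of the problem. In an ellipse, every caustic by reflection from a non-focal source has exactly four cusps. In any other oval, for every source off a fixed longest chord, the number of cusps grows at least linearly with the number of reflections.

## 1. Introduction

### 1.1. Ellipsoids

The *$k$-th caustic* of a point $O$ on a convex surface is the closed curve formed by the $k$-th conjugate points on the geodesics issuing from $O$. We parametrize caustics by the initial direction and count singular points by their parameter values. A cusp is *ordinary* if it is diffeomorphic to $t\mapsto(t^2,t^3)$.

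Jacobi's Last Geometric Statement says that the first caustic of a non-umbilic point of an ellipsoid has exactly four cusps. It was proved by Itoh and Kiyohara in 2004 [IK1]. On the basis of numerical experiments, Sinclair [Si] conjectured that the same holds for all caustics, and predicted where the cusps lie. The case $k\ge2$ is recorded as open in [BT] and, in 2026, in [Us]. We prove the whole conjecture.

**Theorem 1.** *Let $O$ be a non-umbilic point of an ellipsoid in $\mathbb R^3$ centered at the origin. For every $k\ge1$, the $k$-th caustic of $O$ has exactly four singular points, and all four are ordinary cusps. They correspond to the four geodesics leaving $O$ in principal directions, and each lies on a line of curvature through $(-1)^kO$.*

Ellipsoids of revolution are allowed. A section by a plane of symmetry counts as one line of curvature, even if it passes through umbilics.

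In higher dimensions, Itoh and Kiyohara [IK3] determined the singularities of the first conjugate locus of a general point on a $d$-dimensional ellipsoid with distinct axes. They also treated the first $d-1$ loci when the ellipsoid is nearly round. Our method classifies conjugate points of multiplicity one arbitrarily far along the geodesic.

**Theorem 2.** *Let $O$ be a point with distinct principal curvatures on an ellipsoid of dimension $d\ge2$. Suppose that at some point of the tangent space the kernel of $d\exp_O$ is spanned by one vector $w\neq 0$. At that point $\exp_O$ has a Whitney cusp if $w$ is a principal direction at $O$, and a fold otherwise.*

### 1.2. Billiards

An *oval* is a smooth, closed, strictly convex plane curve $\gamma$; its curvature may vanish at some points. Place a light source $O$ inside $\gamma$. The *$n$-th caustic by reflection* $\Gamma_n\subset\mathbb{RP}^2$ is the envelope of the rays from $O$ after $n$ reflections.

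Bor and Tabachnikov [BT] proved that $\Gamma_n$ has at least four cusps for generic $O$. They made two conjectures, refined in [BST] as follows.

1. If $\gamma$ is an ellipse and $O$ is not a focus, then every $\Gamma_n$ has exactly four cusps, all ordinary.
2. If $\gamma$ is not an ellipse, then for some $n$ and an open set of sources, $\Gamma_n$ has more than four cusps.

The first conjecture was known for $n=1$ (see [BGG] and [Us]) and for circles [BST]. For general ellipses, [BST] locates four cusps but does not exclude others. I know of no earlier general result on the second conjecture.

**Theorem 3.** *If $\gamma$ is an ellipse and $O$ is an interior point other than a focus, then for every $n\ge1$ the caustic $\Gamma_n$ has exactly four singular points, and all four are ordinary cusps.*

For a general oval, let $N_n(O)\le\infty$ be the number of times $\Gamma_n$ reverses direction, as defined in §3.1. Under the standing assumption of [BT] that all singularities are ordinary cusps, $N_n(O)$ is the number of cusps. We do not need that assumption; without it, some reversals may be degenerate.

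**Theorem 4.** *Let $\gamma$ be an oval that is not an ellipse, and let $D$ be a longest chord of $\gamma$. For every interior point $O\notin D$,*
$$\liminf_{n\to\infty}\frac{N_n(O)}n>0 .$$

The condition $N_n(O)>4$ is open in $O$, so Theorem 4 proves the second conjecture. Theorems 3 and 4 together show that a single source $O\notin D$ detects ellipses: either $N_n(O)=4$ for all $n$, or $N_n(O)$ grows at least linearly.

### 1.3. Method

Theorems 1–3 follow from two identities, (2.5) and (3.3). Each writes the function whose zeros are the cusps as a positive factor times the derivative of the Joachimsthal integral with respect to the initial direction. No elliptic coordinates or abelian integrals are used.

For Theorem 4, we show that if there are few cusps, the reflected beams contain long convex spirals in the space of lines. These converge to a convex invariant curve of rotation number $1/2$, which only an ellipse can have.

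Section 2 is independent of Sections 3 and 4 and has its own notation.

## 2. Ellipsoids

### 2.1. The Jacobi equation

Let $A$ be a positive definite symmetric matrix, and put
$$\mathcal E=\{x\in\mathbb R^{d+1}:\langle Ax,x\rangle=1\},\qquad q(x)=|Ax|^2 .$$
The second fundamental form and the shape operator $S$ are given by $\mathrm{II}(X,Y)=\langle SX,Y\rangle=\langle AX,Y\rangle/\sqrt q$. By the Gauss equation, the Jacobi operator $R_v=R(\cdot,v)v$ is
$$R_vw=\mathrm{II}(v,v)\,Sw-\mathrm{II}(v,w)\,Sv. \tag{2.1}$$

Let $x(t)$ be a unit speed geodesic with $x(0)=O$ and $\dot x(0)=v$. For a parallel tangent field $e$ along it, put
$$a=\langle A\dot x,\dot x\rangle,\qquad m_e=\frac{\langle A\dot x,e\rangle}{a},\qquad g_e=\frac{\langle Ax,Ae\rangle}{q},\qquad g=g_{\dot x}=\frac{\dot q}{2q}.$$
Since $\dot e$ is normal to $\mathcal E$ and $\langle e,Ax\rangle=0$, we have $\dot e=-(am_e/q)Ax$. Hence, for parallel fields $e,f$,
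$$\frac d{dt}\langle Ae,f\rangle=-a(m_eg_f+m_fg_e).$$
Taking one or both fields equal to $\dot x$ gives
$$\dot a=-2ag,\qquad \dot m_e=gm_e-g_e. \tag{2.2}$$
These three equations show that
$$J=aq\qquad\text{and}\qquad \mu(e,f)=\langle Ae,f\rangle-a\,m_em_f \tag{2.3}$$
are constant along the geodesic. The first is the classical Joachimsthal integral.

By (2.1), $\langle R_{\dot x}e,f\rangle=J\mu(e,f)/q^2$. Thus $q^2R_{\dot x}$ is parallel.

Let $w\perp v$ be a unit eigenvector of $R_v$ with eigenvalue $\lambda>0$, and let $e$ be its parallel transport. The Jacobi field with initial value $0$ and initial derivative $w$ is then $\xi e$, where
$$\ddot\xi+K\xi=0,\qquad \xi(0)=0,\quad \dot\xi(0)=1,\qquad K(t)=\lambda\,\frac{q(O)^2}{q(x(t))^2}>0. \tag{2.4}$$
As $w$ runs through an eigenbasis of $v^\perp$, the kernel of $d\exp_O$ at $rv$, for $r>0$, is spanned by those $w$ for which $\xi(r)=0$. A splitting of the Jacobi equation in a parallel frame also appears in [IK2, Proposition 5.1].

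### 2.2. The derivative of a conjugate time

Suppose that the eigenvalue $\lambda$ is simple, which is automatic if $d=2$. Then $w=w(v)$ is locally a smooth unit vector field on the unit sphere of $T_O\mathcal E$. Let $v(s)$ be an integral curve of this field, and put $x(t,s)=\exp_O(tv(s))$. Primes denote derivatives in $s$, so $v'=w$.

The zeros of $\xi$ are simple, so each depends smoothly on $s$.

**Proposition 5.** *Every positive zero $r(s)$ of $\xi(\cdot,s)$ satisfies*
$$r'=\frac{\mathrm{II}(v,w)}{\mathrm{II}(v,v)}\cdot\frac{3}{\dot\xi(r)^2}\int_0^rK\xi^2\,dt. \tag{2.5}$$

*Proof.* Write $m=m_e$. We have $x'=\xi e$ and $\dot x'=\dot\xi e-\xi(am/q)Ax$. Therefore
$$q'=2qg_e\xi,\qquad a'=2am(\dot\xi-g\xi).$$
By (2.2),
$$\frac{J'}{2J}=m\dot\xi-(gm-g_e)\xi=m\dot\xi-\dot m\xi .$$
The left side does not depend on $t$. Evaluating at $t=0$, we get
$$W:=m\dot\xi-\dot m\xi=m(0)=\frac{\mathrm{II}(v,w)}{\mathrm{II}(v,v)}. \tag{2.6}$$

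Next, differentiate $\lambda=\langle R(w,v)v,w\rangle$. The terms containing $v'=w$ vanish by the antisymmetries of $R$. The remaining terms give $2\langle R_vw,w'\rangle=2\lambda\langle w,w'\rangle=0$. So $\lambda'=0$, and (2.4) yields $K'=-4Kg_e\xi$ and $\dot K=-4Kg$. By (2.2),
$$K'=(\dot Km+4K\dot m)\,\xi. \tag{2.7}$$

As usual in the study of cusps (see [Wa]), we differentiate the Jacobi equation. The function $\eta=\xi'$ satisfies $\ddot\eta+K\eta=-K'\xi$ and $\eta(0)=\dot\eta(0)=0$. Hence $\frac d{dt}(\eta\dot\xi-\dot\eta\xi)=K'\xi^2$. Using (2.7) and then (2.6), we obtain
$$\frac d{dt}\left(\eta\dot\xi-\dot\eta\xi-Km\xi^3\right)=3K\xi^2(\dot m\xi-m\dot\xi)=-3WK\xi^2 .$$
Integration over $[0,r]$ gives $\eta(r)\dot\xi(r)=-3W\int_0^rK\xi^2\,dt$. Finally, differentiating $\xi(r(s),s)=0$ gives $\eta(r)=-\dot\xi(r)\,r'$. ∎

### 2.3. Proof of Theorem 1

Let $d=2$, and let $k_1\ne k_2$ be the principal curvatures at $O$. In a principal frame take $v=(\cos s,\sin s)$ and $w=v'$. Since $K$ is bounded below by a positive constant, $\xi$ has infinitely many zeros $0=r_0<r_1<r_2<\cdots$. The $k$-th caustic is $\Gamma(s)=x(r_k(s),s)$.

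**Number and type of the singular points.** We have
$$W=\frac{(k_2-k_1)\sin s\cos s}{k_1\cos^2s+k_2\sin^2s}.$$
By Proposition 5, $r_k'$ is $W$ times a smooth positive function. So $r_k'$ has exactly four zeros, at the principal directions, and they are simple.

Since $\xi(r_k)=0$, we have $\Gamma'=r_k'\tau$, where $\tau(s)=\dot x(r_k(s),s)$. Thus the singular points of $\Gamma$ are exactly these four zeros. The covariant derivative of $\tau$ in $s$ is $\dot\xi(r_k)e\neq0$. At a singular point, the second and third covariant derivatives of $\Gamma$ are therefore
$$r_k''\,\tau\qquad\text{and}\qquad r_k'''\,\tau+2r_k''\,\dot\xi(r_k)\,e .$$
They are linearly independent, which is the standard criterion for an ordinary cusp.

**Location of the cusps.** Let $v$ be principal, so that $W=0$. By (2.6) and analyticity, $m=c\,\xi$ for a constant $c$. Put $\mu=\mu(e,e)>0$. At $t=r_k$ we have $m=0$ and, by (2.2), $g_e=-\dot m$. Expanding $Ae$ in the orthogonal basis $\dot x,e,Ax$ gives
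$$(A-\mu)\,e(r_k)=-c\,\dot\xi(r_k)\,Ax(r_k),\qquad k\ge0. \tag{2.8}$$

If $c=0$, then $w$ is an eigenvector of $A$. The reflection in $w^\perp$ preserves $\mathcal E$ and fixes $O$ and $v$. The geodesic is then the section $\mathcal E\cap w^\perp$, a line of curvature through both $O$ and $-O$.

Now let $c\ne0$. Then $A-\mu$ is invertible. Indeed, by (2.8) with $k=0$, a nonzero vector in its kernel would be tangent to $\mathcal E$ at $O$. It would be principal, with the same principal curvature as $w$. Since $O$ is not umbilic, it would be parallel to $w$, forcing $c=0$.

The form $Q(y)=\langle(A-\mu)y,y\rangle$ on $\mathbb R^3$ is thus nondegenerate. By (2.3), for all $t$,
$$Q(e)=am^2\ge0,\qquad Q(e-m\dot x)=-\mu m^2\le0 .$$
The paths $e$ and $e-m\dot x$ avoid $0$, and both pass through all the null vectors $e(r_k)$. The null cone of $Q$ has two nappes. One of the sets $\{Q\ge0\}\setminus\{0\}$ and $\{Q\le0\}\setminus\{0\}$ has two components, each containing one nappe. Hence all $e(r_k)$ lie on the same nappe.

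The sign of $\dot\xi(r_k)$ is $(-1)^k$. By (2.8), all the points $(-1)^kx(r_k)$, including $O$, lie on one nappe of the cone
$$\{x:\ \langle(A-\mu)^{-1}Ax,Ax\rangle=0\}.$$
This nappe meets $\mathcal E$ in a closed curve $C$. At $x\in C$, the vector $y=(A-\mu)^{-1}Ax$ is tangent to $\mathcal E$, and it is principal because $Ay=\mu y+Ax$. The gradient of the equation of the cone is $2Ay$, whose tangential part is $2\mu y$. So $C$ is everywhere orthogonal to a principal direction and is a line of curvature. Since $O\in C$ and $x(r_k)\in(-1)^kC$, the theorem follows. ∎

### 2.4. Proof of Theorem 2

We use the following standard criteria [SUY]. Consider a smooth map between manifolds of equal dimension, near a singular point where the Jacobian determinant has nonzero differential. Let $\Delta$ be a nonvanishing multiple of that determinant, and let the vector field $\zeta$ span the kernel along $\{\Delta=0\}$.

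- If $\zeta\Delta\ne0$, the germ is a *fold*, equivalent to $(x,y)\mapsto(x^2,y)$.
- If $\zeta\Delta=0$ and $\zeta\zeta\Delta\ne0$, it is a *Whitney cusp*, equivalent to $(x,y)\mapsto(x^3+xy_1,y)$.

Let the given point be $rv$, with $|v|=|w|=1$. By §2.1, $w$ is an eigenvector of $R_v$. Its eigenvalue is simple, since equal eigenvalues give the same function $\xi$.

The Jacobian determinant of $\exp_O$ at $tv$ is $t^{1-d}$ times the product of the $d-1$ functions $\xi$. Exactly one of them vanishes at $r$, and it does so simply. In polar coordinates $(t,v)$ we may therefore take $\Delta=t-r(v)$ and $\zeta=w(v)$. Then $\zeta\Delta=-r'$ and $\zeta\zeta\Delta=-r''$. By Proposition 5, it suffices to show that $W$ vanishes exactly when $w$ is principal, and that $W'\ne0$ there.

Dividing (2.1) by $\mathrm{II}(v,v)$ gives
$$Sw-W\,Sv=\nu w,\qquad \nu=\lambda/\mathrm{II}(v,v).$$
If $W=0$, then $w$ is principal. Conversely, if $w$ is principal, then $\mathrm{II}(v,w)=0$ because $v\perp w$.

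Suppose $W=W'=0$. Differentiating gives $(S-\nu)w'=\nu'w$, and pairing with $w$ gives $\nu'=0$. Now $w'\perp w$, and $w'\ne0$ because $\langle w',v\rangle=-\langle w,v'\rangle=-1$. So $\nu$ is a multiple principal curvature, contrary to the hypothesis. ∎

## 3. Caustics by reflection

### 3.1. The cusp function

Identify $\mathbb R^2$ with $\mathbb C$. An oriented line has coordinates $(\alpha,p)$, where $e^{i\alpha}$ is its direction and $p=\det(x,e^{i\alpha})$ for any point $x$ on it. The oriented lines form a cylinder $\mathcal L$. For a regular curve $(\alpha(\theta),p(\theta))$ in $\mathcal L$, put
$$I=\alpha'p''-\alpha''p'+p\,\alpha'^3. \tag{3.1}$$

Up to sign, $I$ is the Wronskian of the homogeneous coordinates $(\sin\alpha,-\cos\alpha,-p)$ of the line. Reparametrizations, rescalings and projective changes of coordinates multiply this Wronskian by nonvanishing functions.

In a suitable affine chart, the family of lines is locally $y=tx-f(t)$. Its envelope is $(f',tf'-f)$, with velocity $f''\cdot(1,t)$, and $I$ is a nonvanishing multiple of $f''$. Consequently:

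- the singular points of the envelope are the zeros of $I$;
- its ordinary cusps are the simple zeros of $I$;
- it reverses direction where $I$ changes sign.

Let $M\subset\mathcal L$ be the set of lines meeting the interior of the table. The billiard map $T$ reflects a line at its exit point. It is a diffeomorphism of $M$ preserving $d\alpha\wedge dp$.

Let $\ell_0(\theta)$ be the line through $O$ with direction $e^{i\theta}$, and let $\ell_n=T^n\circ\ell_0$. This is a regular embedded closed curve, with envelope $\Gamma_n$. Denote its function (3.1) by $I_n$. Note that $I_0=0$, since $p''+p=0$ along $\ell_0$.

We define $N_n(O)$ as the number of sign changes of $I_n$. That is, it is the supremum of the numbers $2j$ such that $I_n$ is alternately positive and negative at some $2j$ cyclically ordered points. Since $I_n$ depends continuously on $O$, the condition $N_n(O)>4$ is open.

### 3.2. The effect of one reflection

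Parametrize $\gamma$ counterclockwise by arc length $s$, with tangent angle $\psi$ and curvature $\kappa=d\psi/ds$. Consider a family of rays reflected at $\gamma(s(\theta))$ with angle $\varphi(\theta)\in(0,\pi)$ to the tangent. The incoming and outgoing directions are $\alpha_-=\psi-\varphi$ and $\alpha_+=\psi+\varphi$. Let $I_-$ and $I_+$ be the functions (3.1) of the two families. Primes denote derivatives in $\theta$.

**Proposition 6.** *Wherever $\kappa>0$,*
$$I_+-I_-=6\,\kappa^{4/3}\,s'^2\,\big(\kappa^{-1/3}\sin\varphi\big)'. \tag{3.2}$$

*Proof.* Put $\sigma=s'\sin\varphi$ and $h_\pm=\langle\gamma(s),e^{i\alpha_\pm}\rangle$. Then
$$p_\pm'=\pm\sigma+\alpha_\pm'h_\pm,\qquad h_\pm'=s'\cos\varphi-\alpha_\pm'p_\pm .$$
Substitution in (3.1) gives
$$I_\pm=\pm(\alpha_\pm'\sigma'-\alpha_\pm''\sigma)+\alpha_\pm'^2\,s'\cos\varphi .$$
Subtracting, and using $\psi'=\kappa s'$, we get
$$
\begin{aligned}
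I_+-I_-&=2(\psi'\sigma'-\psi''\sigma)+4\psi'\varphi's'\cos\varphi\\
&=2s'^2\,(3\kappa\varphi'\cos\varphi-\kappa'\sin\varphi).
\end{aligned}
$$
This is (3.2). ∎

### 3.3. Proof of Theorem 3

Let $\gamma=\{\langle Ax,x\rangle=1\}$ with $A=\operatorname{diag}(a^{-2},b^{-2})$. At a reflection point $x$,
$$\kappa=\frac{\det A}{|Ax|^3},\qquad \sin\varphi=\frac{|\langle Ax,e^{i\alpha}\rangle|}{|Ax|},$$
where $(\alpha,p)$ is either the incoming or the outgoing line. The Gram determinant identity and $\langle Ax,x\rangle=1$ give
$$\langle Ax,e^{i\alpha}\rangle^2=\langle Ae^{i\alpha},e^{i\alpha}\rangle-p^2\det A .$$
Hence
$$J:=\kappa^{-1/3}\sin\varphi=(ab)^{-1/3}\sqrt\lambda,\qquad \lambda=a^2\sin^2\alpha+b^2\cos^2\alpha-p^2>0 .$$
So $J$ can be computed from either of the two lines at a reflection, and it has the same value at all reflections of a trajectory. This is the Joachimsthal integral of the elliptic billiard.

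Let $s_k(\theta)$ and $\kappa_k(\theta)$ refer to the $k$-th reflection of $\ell_0(\theta)$. Summing (3.2) gives
$$I_n(\theta)=6\,J'(\theta)\sum_{k=1}^n\kappa_k(\theta)^{4/3}\,s_k'(\theta)^2. \tag{3.3}$$
The sum is positive, because $s_1'>0$ for an interior source. So $I_n$ is a smooth positive multiple of $\lambda'(\theta)$.

For $O=(x_0,y_0)$, evaluating $\lambda$ on $\ell_0(\theta)$ gives
$$\lambda(\theta)=(a^2-x_0^2)\sin^2\theta+2x_0y_0\sin\theta\cos\theta+(b^2-y_0^2)\cos^2\theta .$$
This is constant exactly when $x_0y_0=0$ and $x_0^2-y_0^2=a^2-b^2$, that is, when $O$ is a focus. Otherwise $\lambda=c_0+c_1\cos2(\theta-\theta_0)$ with $c_1\ne0$. Then $I_n$ has exactly four zeros, all simple. ∎

## 4. Few cusps force an ellipse

Let $\gamma$ be any oval, scaled to have perimeter $1$. Let $D$ be a longest chord and $O\notin D$ an interior point. Write $\varphi_k(\theta)$ for the angle at the $k$-th reflection of $\ell_0(\theta)$. We lift the direction of $\ell_k(\theta)$ to $\mathbb R$ by
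$$\alpha_k(\theta)=\theta+2\varphi_1(\theta)+\dots+2\varphi_k(\theta).$$

### 4.1. Rays with prescribed rotation number

**Lemma 7.** *There is $\varepsilon>0$ such that for every $\rho\in(\frac12-\varepsilon,\frac12)$ some $\theta_\rho\in[0,2\pi)$ satisfies*
$$|\alpha_k(\theta_\rho)-\alpha_j(\theta_\rho)-2\pi(k-j)\rho|\le50\qquad\text{for all }j,k\ge0. \tag{4.1}$$

We first recall what we need from Aubry–Mather theory. Put $L(x,y)=|\gamma(x)-\gamma(y)|$ for $0\le y-x\le1$. Elsewhere put $L=-t-t^2$, where $t=\operatorname{dist}(y-x,[0,1])$.

Inside the strip, $-\partial_1L$ and $\partial_2L$ are the cosines of the angles between the chord and $\gamma$ at its two ends. It follows that $L$ is $C^1$ on $\mathbb R^2$, that $\partial_1L$ is strictly increasing in $y$, and that $\partial_2L$ is strictly increasing in $x$. Moreover,
$$|\partial_1L(x,y)|<1\iff0<y-x<1\iff|\partial_2L(x,y)|<1. \tag{4.2}$$
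Also $L(x+1,y+1)=L(x,y)$, and $L\to-\infty$ as $|y-x|\to\infty$. Thus $-L$ satisfies the hypotheses of [Ba].

A sequence $(x_k)_{k\in\mathbb Z}$ is *maximal* if each finite segment maximizes $\sum L(x_k,x_{k+1})$ among segments with the same endpoints. It then satisfies
$$\partial_2L(x_{k-1},x_k)+\partial_1L(x_k,x_{k+1})=0. \tag{4.3}$$
We use the following results [Ba, §§3 and 5].

**(AM1)** Every maximal sequence has a rotation number $\rho$, with $|x_k-x_j-(k-j)\rho|<1$ for all $j,k$. Every real $\rho$ occurs. Termwise limits of maximal sequences are maximal, and the rotation number is continuous under such limits.

**(AM2)** Let $\delta$ be a maximal sequence with $\delta_{k+2}=\delta_k+1$. Any other maximal sequence of rotation number $\frac12$ lies termwise strictly above $\delta$ or termwise strictly below it.

*Proof of Lemma 7.* Put $f(s)=|\gamma(s)-O|$ and, for a sequence $x$,
$$\Delta_k(x)=f'(x_k)+\partial_1L(x_k,x_{k+1}).$$

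*Step 1: if $\rho<\frac12$ is close enough to $\frac12$, then $\Delta_k(x)$ takes both strict signs along each maximal sequence $x$ of rotation number $\rho$.*

Let $\delta$ be the orbit bouncing along $D$, with $\delta_0<\delta_1<\delta_0+1$ and $\delta_{k+2}=\delta_k+1$. It is maximal because each of its steps maximizes $L$. The chord $D$ is normal to $\gamma$ at both ends, so
$$\Delta_k(\delta)=f'(\delta_k)=\frac{\langle\gamma(\delta_k)-O,\gamma'(\delta_k)\rangle}{f(\delta_k)}.$$
The tangents at the two ends of $D$ are opposite, and $O\notin D$. Hence $\Delta_0(\delta)\Delta_1(\delta)<0$.

Suppose the assertion fails for maximal sequences $x^j$ whose rotation numbers tend to $\frac12$ from below. Since $x^j_k-\delta_k\to\mp\infty$ as $k\to\pm\infty$, there is an index $k$ with $x_k^j\ge\delta_k$ and $x_{k+1}^j\le\delta_{k+1}$. The shift $(x_k)\mapsto(x_{k+2}-1)$ fixes $\delta$. Applying its powers and passing to a subsequence, we may assume that $k$ does not depend on $j$.

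By (AM1), a further subsequence converges to a maximal sequence of rotation number $\frac12$. The limit is neither strictly above nor strictly below $\delta$, so it equals $\delta$ by (AM2). Then $\Delta_0(x^j)\Delta_1(x^j)<0$ for large $j$, a contradiction.

*Step 2: construction of the ray.*

Fix such a $\rho$ and $x$. Shifting indices and adding integers, we obtain maximal sequences $y,z$ of rotation number $\rho$ with
$$\Delta_1(y)>0>\Delta_1(z),\qquad 0\le y_1<1,\qquad 3\le z_1<4 .$$
By (AM1),
$$-1<y_k-(k-1)\rho<2<z_k-(k-1)\rho<5 .$$

Set $s_{n+1}=y_{n+1}$ and maximize
$$F=f(s_1)+\sum_{k=1}^nL(s_k,s_{k+1})$$
over the box $y_k\le s_k\le z_k$, $1\le k\le n$. On the face $s_k=y_k$ we have $\partial F/\partial s_k\ge0$, and on the face $s_k=z_k$ we have $\partial F/\partial s_k\le0$. This follows from the monotonicity of $\partial_1L$ and $\partial_2L$, together with (4.3) when $k\ge2$ and the signs of $\Delta_1$ when $k=1$. So a maximum point is a critical point of $F$.

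Let $n\to\infty$ and take a diagonal subsequence. We obtain $(s_k)_{k\ge1}$ with $y_k\le s_k\le z_k$ which satisfies $\Delta_1(s)=0$, and satisfies (4.3) for $k\ge2$. Since $|f'|<1$, induction using (4.2) gives $0<s_{k+1}-s_k<1$ for all $k$. The equations therefore say that $O,\gamma(s_1),\gamma(s_2),\dots$ is a billiard trajectory. Let $\theta_\rho$ be its initial direction.

Since $\psi(s_{i+1})-\psi(s_i)=\varphi_i+\varphi_{i+1}$, we have
$$\alpha_k-\alpha_j=\psi(s_{k+1})-\psi(s_{j+1})-\varphi_{k+1}+\varphi_{j+1}.$$
Also $|s_{k+1}-s_{j+1}-(k-j)\rho|<6$, and $|\psi(s)-\psi(\tilde s)-2\pi(s-\tilde s)|\le2\pi$ for all $s,\tilde s$. So the left side of (4.1) is at most $12\pi+2\pi+\pi<50$. ∎

### 4.2. Arcs on which $I$ does not change sign

The next lemma takes place in the universal cover $\mathbb R^2$ of $\mathcal L$.

**Lemma 8.** *Let $(\alpha,p):[t_0,t_1]\to\mathbb R^2$ be a smooth regular injective arc with $I\ge0$ throughout or $I\le0$ throughout. Let $[\alpha_-,\alpha_+]$ be the range of $\alpha$, and suppose its length exceeds $2\pi$. Then the part of the arc over $(\alpha_-+\pi,\alpha_+-\pi)$ is the graph of a smooth function $p=u(\alpha)$, and $u+u''$ does not change sign.*

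*Proof.* Choose $t_\pm$ with $\alpha(t_\pm)=\alpha_\pm$. After reversing the parameter and replacing $p$ by $-p$ as needed, we may assume that $t_-<t_+$ and $I\ge0$.

Use Euclidean arc length, so that $(\alpha',p')=(\cos\vartheta,\sin\vartheta)$ with $\vartheta$ continuous. Then $I=\vartheta'+p\cos^3\vartheta$. For every $c\in\frac\pi2+\pi\mathbb Z$ it follows that $\vartheta'\ge-C|\vartheta-c|$, where $C=\max|p|$. Gronwall's inequality gives:

$(*)$ Each of the inequalities $\vartheta\ge c$ and $\vartheta>c$, once true, remains true.

We now use Hopf's secant argument. On the triangle $t_-\le t\le \tilde t\le t_+$, the direction of the secant from time $t$ to time $\tilde t$ has a continuous real angle, equal to $\vartheta$ on the diagonal. On the connected union of the sides $t=t_-$ and $\tilde t=t_+$, the secants have nonnegative $\alpha$-component. So, after subtracting a multiple of $2\pi$, both $\vartheta(t_-)$ and $\vartheta(t_+)$ lie in $[-\frac\pi2,\frac\pi2]$.

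By $(*)$, $\vartheta$ stays in this range on $[t_-,t_+]$. It can equal $-\frac\pi2$ only on an initial interval, and $\frac\pi2$ only on a final interval. So over $(\alpha_-,\alpha_+)$ this subarc is a smooth graph $p=u(\alpha)$. Since $I=\alpha'^3(u+u'')$ there, we have $u+u''\ge0$.

We claim that $\alpha\ge\alpha_+-\pi$ on $[t_+,t_1]$. Suppose instead that the minimum of $\alpha$ there is $\alpha_*=\alpha(t_*)<\alpha_+-\pi$. The argument above, with angles shifted by $\pi$, applies to $[t_+,t_*]$. Over $(\alpha_*,\alpha_+)$ this subarc is a graph $p=v(\alpha)$ traversed from right to left, so $v+v''\le0$.

The two graphs are joined by a vertical segment, possibly a single point. On it $\vartheta=\frac\pi2$, since $(*)$ excludes $-\frac\pi2$. Thus $p$ increases near this segment, and $v>u$ near $\alpha_+$. By injectivity, $w=v-u$ is positive on all of $(\alpha_*,\alpha_+)$. For an interval $[\beta,\beta+\pi]\subset(\alpha_*,\alpha_+)$ we get the contradiction
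$$0\ge\int_\beta^{\beta+\pi}(w+w'')\sin(\alpha-\beta)\,d\alpha=w(\beta)+w(\beta+\pi)>0 .$$

This proves the claim. Applying it to the arc $t\mapsto(-\alpha(-t),p(-t))$, which also has $I\ge0$, gives $\alpha\le\alpha_-+\pi$ on $[t_0,t_-]$. The lemma follows. ∎

### 4.3. Proof of Theorem 4

Assume that $\liminf N_n/n=0$, where $N_n=N_n(O)$. We show that $\gamma$ is an ellipse.

Choose $R$ such that $|p|\le R$ on $\overline M$. By strict convexity, the reflection angle $\varphi$ extends continuously to $\overline M$, and $T$ extends to a homeomorphism of $\overline M$ fixing the boundary pointwise. Extend $T$ by the identity to an area-preserving homeomorphism of $\mathcal L$.

**Step 1: long, nearly periodic graphs.**

Fix an integer $m\ge100$ with $1/m<\varepsilon$. By our assumption, we can choose $n$ with
$$n/m^2-1>(m+1)(N_n+3).$$
In particular $n>m$. Divide $[0,2\pi]$ into at most $N_n+3$ closed intervals, each of length less than $\pi$, on each of which $I_n\ge0$ or $I_n\le0$.

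The interval $(\frac12-\frac1m,\frac12)$ contains at least $n/m^2-1$ multiples $\rho$ of $m/n$. So one of our closed intervals, call it $\Theta_m$, contains $\theta_\rho$ for $m+2$ of these $\rho$. By (4.1), the corresponding values $\alpha_n(\theta_\rho)$ differ pairwise by at least
$$2\pi m-100-\pi\ge5m .$$

Apply Lemma 8 to the lift of $\ell_n|_{\Theta_m}$, and call the resulting function $u_m$. Discard the smallest and the largest of the $m+2$ values $\alpha_n(\theta_\rho)$. The intervals of radius $2m$ about the other $m$ values are disjoint and lie in the domain of $u_m$.

Since $\ell_n$ is embedded in the cylinder, $u_m(\alpha+2\pi)-u_m(\alpha)$ never vanishes, and so has constant sign. Its integral over its whole domain telescopes and has absolute value at most $4\pi R$. Hence one of the $m$ values, say $a_m=\alpha_n(\theta_{\rho_m})$, satisfies
$$\int_{a_m-m}^{a_m+m}|u_m(\alpha+2\pi)-u_m(\alpha)|\,d\alpha\le\frac{4\pi R}m. \tag{4.4}$$
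Translate the graph by a multiple of $2\pi$ so that $a_m\in[0,2\pi]$.

**Step 2: the limit curve.**

Let $m\to\infty$ along a subsequence on which $\pm(u_m+u_m'')\ge0$ with a fixed sign. The functions $\pm u_m+R\alpha^2/2$ are convex and locally uniformly bounded, and their domains exhaust $\mathbb R$. So a further subsequence of $u_m$ converges locally uniformly to a function $u$.

By (4.4), $u$ is $2\pi$-periodic. Also $\pm(u+u'')\ge0$ in the sense of distributions. The graph of $u$ is a closed curve $G\subset\overline M$.

We may also assume that the lines $z_m=\ell_n(\theta_{\rho_m})$ converge to some $z\in G$. For $k\le n$ we have
$$2\sum_{i=1}^k\varphi(T^{-i}z_m)=\alpha_n(\theta_{\rho_m})-\alpha_{n-k}(\theta_{\rho_m}).$$
Since $\rho_m\to\frac12$, (4.1) gives in the limit
$$\left|\sum_{i=1}^k\left(\varphi(T^{-i}z)-\frac\pi2\right)\right|\le25\qquad\text{for all }k\ge1. \tag{4.5}$$

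**Step 3: $G$ is invariant.**

The arc $\ell_n(\Theta_m)$ is disjoint from its image under $T$. Indeed, $T\ell_n(\theta)=\ell_n(\tilde\theta)$ implies $T\ell_0(\theta)=\ell_0(\tilde\theta)$. A line through $O$ that reflects to a line through $O$ is reversed by the reflection. So $\tilde\theta\equiv\theta+\pi\pmod{2\pi}$, which is impossible within $\Theta_m$.

Therefore the image under $T$ of the graph of $u_m|_{[0,2\pi]}$, lifted by $\alpha\mapsto\alpha+2\varphi$, lies entirely above or entirely below the graph of $u_m$. Passing to the limit along a subsequence, we find that $T(G)$ lies weakly on one side of $G$. Say it lies weakly above; the other case is symmetric.

The set $U=\{p<u(\alpha)\}\subset\mathcal L$ is connected, meets $T(U)$, and misses $\partial T(U)=T(G)$. So $U\subset T(U)$. Since $T$ preserves area and is the identity outside a compact set, $T(U)\setminus U$ has area zero. The open set $T(U)\setminus\overline U$ is then empty, so $T(G)\subset\overline U\setminus U=G$. A circle does not embed in a proper subset of a circle, so $T(G)=G$.

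**Step 4: $\gamma$ is an ellipse.**

This step follows the idea of Arnold and Bialy's proof [AB] of a theorem of Innami [In].

A continuous $2\pi$-periodic function $h$ with $h+h''\ge0$ is the support function of a compact convex set. So there is a compact convex set $B$ such that, according to the sign in Step 2,
$$u(\alpha)=\max_{x\in B}\det(x,e^{i\alpha})\qquad\text{or}\qquad u(\alpha)=\min_{x\in B}\det(x,e^{i\alpha}).$$
Thus $G$ consists of the oriented supporting lines of $B$ that have $B$ on one fixed side, left or right. Since $G\subset\overline M$, the set $B$ lies in the closed table.

Suppose $B$ has an interior point. Then $G$ cannot contain both a line and its reverse. A line with $\varphi=\frac\pi2$ is reversed by $T$, so Step 3 implies $\varphi\ne\frac\pi2$ on $G$. As $G$ is compact and connected, $\varphi-\frac\pi2$ has constant sign on $G$ and is bounded away from zero. This contradicts (4.5).

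Hence $B$ is a segment $[F_1,F_2]$, possibly a point. Fix a line containing $B$, and let $X\in\gamma$ lie off this line. Exactly two lines of $G$ pass through $X$. One is directed from an endpoint of $B$ to $X$, and the other from $X$ to the other endpoint.

The first line exits the table at $X$. Its reflection is a different oriented line of $G$ through $X$, so it is the second line. The law of reflection now gives
$$\frac d{ds}\big(|\gamma(s)-F_1|+|\gamma(s)-F_2|\big)=0$$
at all but at most two points of $\gamma$. By continuity the sum of the two distances is constant, and $\gamma$ is an ellipse with foci $F_1$ and $F_2$. ∎
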